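\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Pv}{\mathbf{P}}
\newcommand{\Hv}{\mathbf{H}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\m}{\mathbf{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Biaxial Rings and Uniaxial Rigidity of\\ Nematic Equilibria in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider equilibria of the Landau--de Gennes (LdG) energy on three-dimensional domains, with no symmetry assumption. For global minimizers below an absolute reduced temperature, and in any limit in which the biaxial coherence length $\ell$ tends to zero, we prove (i) that there is no isotropic point, with sharp bounds on the gradient and on the norm, and (ii) that each defect core contains a closed, negatively uniaxial disclination ring of diameter comparable to $\ell$. In the low-temperature limit we also prove (iii) an energy expansion with a universal core constant, which forces the limiting harmonic map to have the largest possible number of singularities. Finally, we classify the uniaxial equilibria at every temperature: a solution that is uniaxial on a set of positive measure has a constant director or is a radial hedgehog. This proves a conjecture of Lamy for the standard bulk potential and for a large class of analytic potentials.
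\end{abstract}

\section{Introduction}

The molecules of a nematic liquid crystal flow freely but share a local orientation. The Landau--de Gennes (LdG) theory records this orientation in a symmetric traceless matrix $\Q$. The state is isotropic if $\Q=0$, uniaxial if two eigenvalues coincide, and biaxial otherwise. The bulk energy favours uniaxial states, but these cannot fill the core of a point defect without melting. Two questions follow: what does the core of an energy minimizer look like, and when can an equilibrium remain uniaxial?

Henao, Majumdar and Pisante \cite{HMP} study both questions as the reduced temperature $t$ tends to infinity, with the elastic constant $L$ fixed. Their first theorem, which refines \cite{CL}, states that global minimizers converge to a minimizing harmonic map and that their norm tends uniformly to one. Near each singularity they find a maximally biaxial point, a uniaxial point and a strongly biaxial region of diameter of order $t^{-1/4}$. They conjecture that each core is a biaxial torus. Their second theorem states that minimizers in the class of uniaxial tensors are not stable critical points for large $t$.

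Later work on cores concerns other regimes. Dipasquale, Millot and Pisante \cite{DMP1} keep the biaxial coherence length $\ell$ fixed and penalize the norm. They exclude melting and, for boundary data of odd degree, find linked biaxiality regions and level surfaces of positive genus. Rates of convergence in that regime are obtained in \cite{FWW2}, and the local structure of disclinations under the norm constraint is studied in \cite{GW}. Rings are constructed within axially symmetric classes in \cite{Yu,DMP2}, and axial symmetry is proved in \cite{DSZ} for unit-norm Dirichlet minimizers in a ball with radial data. For fixed $t$ and $L\to0$, a blow-up profile is obtained in \cite{GZ} and the optimal order of the bulk energy in \cite{FWW1}.

Theorem~\ref{th:core} strengthens the first theorem of \cite{HMP} in three ways. First, it holds for all $t$ above an absolute threshold, as soon as $\ell\to0$. The threshold in \cite{CL} depends on $L$ and on the domain, so neither \cite{CL} nor \cite{HMP} covers $L\to0$ at a fixed temperature. Second, the uniaxial point becomes a disclination ring, the maximally biaxial point becomes a set of area at least of order $\ell^2$, and the convergence of the norm acquires its exact rate $t^{-1/2}$. Third, we find the next term of the minimal energy as $t\to\infty$, and with it a rule that selects among the possible limiting maps.

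On the second question, Lamy \cite{La} proves that uniaxial equilibria have a constant director in one and two dimensions, and that they are radial hedgehogs in a ball with radial anchoring. He conjectures that the hedgehog is the only non-trivial uniaxial equilibrium in three dimensions. Majumdar and Wang \cite{MW} verify this under additional structural assumptions. Theorem~\ref{th:rigid} proves the conjecture. It is a local statement and uses no boundary condition, minimality, stability or restriction on the temperature. In particular, the constrained minimizers in the second theorem of \cite{HMP} are not critical points at all, at any temperature, unless the domain is a ball or a spherical shell with hedgehog data.

Section~\ref{sec:2} states the two theorems, Section~\ref{sec:3} proves them, and Section~\ref{sec:4} describes what remains open.

\section{Statement of results}\label{sec:2}

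Let $S_0$ be the space of symmetric traceless $3\times3$ matrices, with $|\Q|^2=\tr\Q^2$ and unit sphere $\Sp^4$. We call $\Q$ \emph{uniaxial} if
\begin{equation}\label{eq:uni}
\Q=s\Big(\n\otimes\n-\frac{\I}{3}\Big),\qquad s\in\R,\quad \n\in\Sp^2,
\end{equation}
where $s=0$ is allowed. For $\Q\neq0$ put
\[
b(\Q)=\sqrt6\,\frac{\tr\Q^3}{|\Q|^3}\in[-1,1],\qquad \beta^2=1-b^2 .
\]
The values $b=1$ and $b=-1$ correspond to \eqref{eq:uni} with $s>0$ and $s<0$, and $\beta^2=1$ is maximal biaxiality. The largest eigenvalue is simple when $b>-1$, and the smallest is simple when $b<1$.

The LdG energy is $\int_\Omega\frac L2|\nabla\Q|^2+f_B(\Q)$, where $L>0$ and
\begin{equation}\label{eq:fB}
f_B(\Q)=\frac A2\tr\Q^2-\frac B3\tr\Q^3+\frac C4(\tr\Q^2)^2,\qquad A\in\R,\quad B,C>0 .
\end{equation}
Its critical points are real analytic in $\Omega$ and solve
\begin{equation}\label{eq:EL0}
L\Delta\Q=Df_B(\Q),
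\end{equation}
where $D$ is the gradient in $S_0$. For $A<0$ we use the parameters of \cite{HMP},
\[
t=\frac{27|A|C}{B^2},\qquad h_+=\frac{3+\sqrt{9+8t}}4,\qquad s_+=\frac{Bh_+}{3C},\qquad \bar L=\frac{27CL}{2B^2},
\]
and we set
\[
\mu=\frac t{\bar L},\qquad \lambda=\frac{h_+}{\bar L},\qquad \ell=\lambda^{-1/2}.
\]
For $t\ge2$ we have $\mu\geq\lambda$, $\mu/\lambda\sim t^{1/2}$ and $\ell\sim\bar L^{1/2}t^{-1/4}$. Here $X\sim Y$ means that $X/Y$ stays between two positive constants. After dividing $\Q$ by $s_+\sqrt{2/3}$, the energy becomes, up to an additive constant and a positive factor,
\begin{equation}\label{eq:E}
E(\Q;\Omega)=\int_\Omega e(\Q),\qquad e(\Q)=\frac12|\nabla\Q|^2+f(\Q),\qquad f=\mu V+\lambda W,
\end{equation}
with
\[
V=\frac18(1-|\Q|^2)^2,\qquad W=\frac18\big(1+3|\Q|^4-4\sqrt6\tr\Q^3\big).
\]
The potential $W$ is non-negative and vanishes exactly on
\[
\Nc=\Big\{\sqrt{3/2}\,\big(\n\otimes\n-\I/3\big):\n\in\Sp^2\Big\}.
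\]

In the Dirichlet problem, $\Omega\subset\R^3$ is bounded, connected and smooth. The admissible maps are those in $W^{1,2}(\Omega;S_0)$ with trace $\Q_b=\sqrt{3/2}\,(\n_b\otimes\n_b-\I/3)$, where $\n_b:\partial\Omega\to\Sp^2$ is smooth. Admissible $\Nc$-valued maps exist \cite{HL}.

\begin{definition}
A limiting harmonic map is a minimizer of $\frac12\int_\Omega|\nabla\Q|^2$ among admissible $\Nc$-valued maps. The minimum is denoted by $E_0$.
\end{definition}

Such a map has finitely many singular points, each modelled on a unit hedgehog
\[
\Hv_T(x)=\sqrt{\frac32}\Big(\frac{Tx\otimes Tx}{|x|^2}-\frac\I3\Big),\qquad T\in O(3).
\]
For $\Sp^4$-valued maps let $F(\Pv;G)=\int_G\frac12|\nabla\Pv|^2+W(\Pv)$. Let $m(R)$ be the minimum of $F(\cdot\,;B_R)$ among $\Sp^4$-valued maps equal to $\Hv_T$ on $\partial B_R$; it does not depend on $T$. The hedgehog itself has energy $12\pi R$, and we define
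\begin{equation}\label{eq:gamma}
\gamma=\sup_{R>0}\big(12\pi R-m(R)\big).
\end{equation}

\begin{theorem}\label{th:core}
There is an absolute constant $t_0$ with the following property. Let $\Q_j$ be global minimizers of the energies $E_j$ in \eqref{eq:E}, with parameters $t_j\ge t_0$ and $\ell_j\to0$. Along a subsequence, $\Q_j$ converges to a limiting harmonic map $\Q^0$, strongly in $W^{1,2}$ and uniformly on compact subsets of $\overline\Omega\setminus\Sigma$, where $\Sigma=\{x_1,\dots,x_N\}$ is the singular set of $\Q^0$.

Fix disjoint closed balls $G_i\subset\Omega$ centred at the points $x_i$. There are points $a_{ij}\to x_i$ and a constant $K$ such that, with
\[
d_j(x)=\ell_j+\min_i|x-a_{ij}|\qquad(d_j=1\text{ if }N=0),
\]
the following hold for large $j$.
\begin{enumerate}[(i)]
\item Everywhere in $\overline\Omega$ we have $|\Q_j|\ge\frac12$ and
\[
|\nabla\Q_j|\le\frac K{d_j},\qquad \dist(\Q_j,\Nc)\le K\frac{\ell_j^2}{d_j^2},\qquad 0\le1-|\Q_j|\le\frac{K}{\sqrt{t_j}}\,\frac{\ell_j^2}{d_j^2}.
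\]
\item For each $i$ there are simple closed curves
\[
\Gamma^-\subset G_i\cap\{b(\Q_j)=-1\},\qquad \Gamma^+\subset\partial G_i\cup\big(G_i\cap\{b(\Q_j)=1\}\big)
\]
with odd linking number, and $\diam\Gamma^-\sim\ell_j$. The leading eigenvector of $\Q_j$ changes sign on going once around $\Gamma^+$. For every regular value $\vartheta$ of $b(\Q_j)$ with $-1<\vartheta<\min_{\partial G_i}b(\Q_j)$, the closed surface $G_i\cap\{b(\Q_j)=\vartheta\}$ has a component of positive genus.
\item For each $i$ and each fixed $\delta\in(0,1)$,
\[
\max_{G_i}|\nabla\Q_j|\sim\ell_j^{-1},\qquad \max_{G_i}(1-|\Q_j|)\sim t_j^{-1/2},\qquad \diam\big(G_i\cap\{\beta^2(\Q_j)>\delta\}\big)\sim\ell_j,
\]
and $\mathcal H^2\big(G_i\cap\{\beta^2(\Q_j)=1\}\big)\ge\ell_j^2/K$.
\end{enumerate}
If in addition $t_j\to\infty$, then the following hold.
\begin{enumerate}[(i)]\setcounter{enumi}{3}
\item Along a subsequence, $\Q_j(a_{ij}+\ell_j\,\cdot)$ converges in $C^1_{\rm loc}(\R^3)$ to a smooth map $\Pv_i:\R^3\to\Sp^4$ which minimizes $F$ on every ball. As $r\to\infty$, $\Pv_i(r\,\cdot)$ converges uniformly on $\Sp^2$ to a unit hedgehog.
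\item We have $0<\gamma<\infty$ and
\[
E_j(\Q_j;\Omega)=E_0-N\gamma\,\ell_j+o(\ell_j).
\]
No limiting harmonic map has more singular points than $\Q^0$.
\end{enumerate}
\end{theorem}

The regime of \cite{HMP} is the case where $\bar L$ is fixed and $t_j\to\infty$, so that $\ell_j\sim t_j^{-1/4}$.

\begin{theorem}\label{th:rigid}
\begin{enumerate}[(i)]
\item Let $f_B$ be given by \eqref{eq:fB}. More generally, let $f_B:S_0\to\R$ be real analytic and invariant under conjugation by rotations, and suppose that its Taylor series at $0$ has a non-zero term of degree $2$, $3$ or $4$. Let $\Q$ be a $C^2$ solution of \eqref{eq:EL0} on a connected open set $\Omega\subset\R^3$, and suppose that $\Q$ is uniaxial on a set of positive measure. Then one of the following holds.
\begin{enumerate}[(a)]
\item $\Q$ has the form \eqref{eq:uni} in $\Omega$ with $\n$ constant.
\item There are $a\in\R^3$ and $T\in O(3)$ such that $\Q$ has the form \eqref{eq:uni} in $\Omega\setminus\{a\}$ with
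\[
\n(x)=T\frac{x-a}{|x-a|},\qquad \nabla s\times(x-a)=0 .
\]
\end{enumerate}
\item Consider the Dirichlet problem for \eqref{eq:E}, with any $t>0$, any $\bar L>0$ and non-constant $\Q_b$. If a critical point $\Q$ is uniaxial on a set of positive measure, then $\Omega$ is a ball or a spherical shell centred at some point $a$, and $\Q(x)=h(|x-a|)\,\Hv_T(x-a)$ with $h=1$ on the boundary. For all other domains and data, every critical point is biaxial almost everywhere.
\end{enumerate}
\end{theorem}

Some hypothesis on the potential is necessary in (i). For $f_B=|\Q|^6$, equation \eqref{eq:EL0} is invariant under the Kelvin transform $\Q\mapsto|x|^{-1}\Q(x/|x|^2)$. Applied to a local hedgehog solution centred at $a\ne0$, this transform gives a uniaxial solution whose director has circular arcs as level curves. Such a solution is of neither type (a) nor type (b).

\section{Proof of the theorems}\label{sec:3}

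The letters $K$ and $c$ denote positive constants that may change from line to line and never depend on $j$. We use two known facts about harmonic maps in dimension three.
\begin{enumerate}
\item[(H1)] A locally minimizing $\Nc$-valued map lifts on each ball to a minimizing $\Sp^2$-valued map \cite{BZ}. It is smooth off a discrete set \cite{SU1}, and a limiting harmonic map is smooth near $\partial\Omega$ \cite{SU2}. At a singular point, every sequence of blow-ups has a subsequence converging to some $\Hv_T$, strongly in $W^{1,2}_{\rm loc}(\R^3)$ and in $C^1_{\rm loc}(\R^3\setminus\{0\})$ \cite{SU1,BCL}. The normalized energy $r^{-1}\int_{B_r}\frac12|\nabla\Q|^2$ about that point decreases to $12\pi$ as $r\downarrow0$, and it is constant only if the map is homogeneous of degree zero.
\item[(H2)] A locally minimizing $\Sp^4$-valued harmonic map is smooth \cite[Theorem 2.7]{SU3}.
\end{enumerate}

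Until the proof of Theorem~\ref{th:rigid}, we assume $\mu\ge\lambda$. A \emph{solution} is a smooth map with $|\Q|\le1$ that satisfies
\begin{equation}\label{eq:EL}
\Delta\Q=Df(\Q)=\frac\mu2(|\Q|^2-1)\Q+\frac{3\lambda}2\Big(|\Q|^2\Q-\sqrt6\,\Q^2+\frac{\sqrt6}3|\Q|^2\I\Big).
\end{equation}
Global minimizers are smooth up to the boundary. They satisfy $|\Q|\le1$ by the maximum principle, since $\Q:Df(\Q)>0$ for $|\Q|>1$. Passing from $\Q$ to $\Q(x+r\,\cdot)$ multiplies both $\lambda$ and $\mu$ by $r^2$. We write
\[
\Theta(x,r)=r^{-1}E(\Q;\Omega\cap B_r(x)).
\]

We shall use the identity
\begin{equation}\label{eq:W}
8W=(1-|\Q|)^2(1+2|\Q|+3|\Q|^2)+4|\Q|^3(1-b).
\end{equation}
For $\Q$ near $\Nc$, let $\Pi\Q$ be the nearest point of $\Nc$ and let $\theta$ be the angle between $\Q$ and $\Pi\Q$. Then $b=\cos3\theta$, so $V\sim(1-|\Q|)^2$ and $W\sim(1-|\Q|)^2+\theta^2$. For $\tau\in[0,1]$, let $\Pi_\tau$ be the dilation of the fibres of this tubular neighbourhood that multiplies both $1-|\Q|$ and $\theta$ by $\tau$. It is smooth in $(\tau,\Q)$, preserves $\Sp^4$, and joins $\Pi_0=\Pi$ to $\Pi_1=\mathrm{id}$. Its differential has norm one at points of $\Nc$. Hence
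\begin{equation}\label{eq:Pi}
\begin{gathered}
V(\Pi_\tau\Q)\le KV(\Q),\qquad W(\Pi_\tau\Q)\le KW(\Q),\\
|\partial_\tau\Pi_\tau\Q|\le K\dist(\Q,\Nc),\qquad \|D\Pi_\tau(\Q)\|\le1+K\dist(\Q,\Nc).
\end{gathered}
\end{equation}

The first lemma follows \cite[Lemmas 2 and 9]{MZ}. We include the proof to show that the constant does not depend on the potential.

\begin{lemma}\label{le:mono}
For a solution, $\Theta(x,r)$ is non-decreasing in $r$ as long as $B_r(x)\subset\Omega$. For a global minimizer, if $x,z\in\overline\Omega$, $|z-x|\le r$ and $\rho\le r$, then
\begin{equation}\label{eq:mono}
\Theta(z,\rho)\le4\Theta(x,4r)+Kr,\qquad K=K(\Omega,\Q_b).
\end{equation}
If $B_{4r}(x)\subset\Omega$, then \eqref{eq:mono} holds with $K=0$ for every solution.
\end{lemma}

\begin{proof}
The tensor $S_{kl}=e\,\delta_{kl}-\partial_k\Q:\partial_l\Q$ is divergence free and has trace $e+2f$. Testing it with $y-z$ on $\Omega\cap B_r(z)$ gives, for a.e.\ $r$,
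\[
r^2\frac{d}{dr}\Theta(z,r)\ge-\int_{\partial\Omega\cap B_r(z)}S\nu\cdot(y-z),
\]
where $\nu$ is the outer normal. This proves the interior statements.

On $\partial\Omega$ we have $f=0$, so for any vector $X$
\[
S\nu\cdot X=\tfrac12\big(|\nabla_{\rm tan}\Q_b|^2-|\partial_\nu\Q|^2\big)X\cdot\nu-\partial_\nu\Q:\partial_{X_{\rm tan}}\Q_b .
\]
Testing $S$ on $\Omega$ with a smooth extension of $\nu$, and using $E(\Q;\Omega)\le E_0$, gives $\int_{\partial\Omega}|\partial_\nu\Q|^2\le K$. For $y,z'\in\partial\Omega$ we have $|(y-z')\cdot\nu(y)|\le K|y-z'|^2$. The Cauchy--Schwarz inequality now yields $\frac d{dr}\Theta(z',r)\ge-K$.

Let $d=\dist(z,\partial\Omega)$. If $d\ge r$, then $\Theta(z,\rho)\le\Theta(z,r)\le4\Theta(x,4r)$. Otherwise let $z'$ be a nearest boundary point to $z$ and let $\rho'=\max(\rho,d)$. Then
\[
\Theta(z,\rho)\le\Theta(z,\rho')\le2\Theta(z',2\rho')\le2\Theta(z',2r)+Kr\le4\Theta(x,4r)+Kr. \qedhere
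\]
\end{proof}

The next estimate replaces the Bochner inequality of \cite{HMP}. It uses barriers as in \cite{BBH,NZ}, but treats the two parts of the potential separately.

\begin{lemma}\label{le:point}
Let $\Q$ be a solution with $e(\Q)\le r^{-2}$ in $\Omega\cap B_r(x)$ and $\Q\in\Nc$ on $\partial\Omega\cap B_r(x)$. Then, with an absolute constant $K_0$,
\[
\mu(1-|\Q|^2)+\lambda\dist(\Q,\Nc)+|\Delta\Q|\le K_0r^{-2}\qquad\text{in }\Omega\cap B_{r/2}(x).
\]
\end{lemma}

\begin{proof}
We may take $r=1$. Suppose that a continuous function $0\le u\le2$ on $\overline\Omega\cap\overline B_{1/4}(z)$ vanishes on $\partial\Omega$ and satisfies $-\Delta u+\omega u\le M$ where $u>0$, with constants $\omega,M>0$. Comparison with $(M+192)/\omega+32|y-z|^2$ gives
\begin{equation}\label{eq:barrier}
\omega u(z)\le M+192 .
\end{equation}

Let $\phi=1-|\Q|^2$. By \eqref{eq:EL},
\[
-\Delta\phi=2|\nabla\Q|^2-\mu|\Q|^2\phi+3\lambda|\Q|^3(|\Q|-b).
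\]
Now $|\Q|^2\phi=\phi-8V$, and $-\phi\le|\Q|^3(|\Q|-b)\le2W$ by \eqref{eq:W}. Therefore
\begin{equation}\label{eq:phi}
-\Delta\phi+\mu\phi\le8e,\qquad -\Delta\phi+4\mu\phi\ge2|\nabla\Q|^2 .
\end{equation}
The first inequality and \eqref{eq:barrier} give $\mu\phi\le K$ in $\Omega\cap B_{3/4}(x)$.

The bound on $\lambda\dist(\Q,\Nc)$ is trivial if $\lambda$ is below any given absolute constant. Since $W\le1/\lambda$, we may thus assume that $\Q$ takes values in a small fixed neighbourhood of $\Nc$. Let $q_1>q_2\ge q_3$ be the eigenvalues, let $\n_1$ be the leading unit eigenvector, and put $\chi=q_2-q_3$. Then $\chi=\sqrt2\,|\Psi(\Q)|$, where
\[
\Psi(\Q)=\Q-\tfrac32q_1(\n_1\otimes\n_1-\I/3)
\]
is a smooth function of $\Q$ near $\Nc$. Where $\chi>0$, convexity of the norm gives $\Delta\chi\ge D\chi(\Q):\Delta\Q-K|\nabla\Q|^2$. The right side of \eqref{eq:EL} is diagonal in an eigenbasis of $\Q$, so
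\[
D\chi(\Q):\Delta\Q=\chi\Big[-\frac\mu2\phi+\frac{3\lambda}2\big(|\Q|^2+\sqrt6\,q_1\big)\Big]\ge\lambda\chi-K\qquad\text{in }\Omega\cap B_{3/4}(x).
\]
By \eqref{eq:barrier}, $\lambda\chi\le K$ in $\Omega\cap B_{1/2}(x)$. Finally, $\dist(\Q,\Nc)\le K(\phi+\chi)$ near $\Nc$, and in all cases $|Df(\Q)|\le\mu\phi+K\lambda\dist(\Q,\Nc)$.
\end{proof}

\begin{lemma}\label{le:eps}
Let $\Q_j$ be solutions, with arbitrary parameters $\mu_j\ge\lambda_j$, in a fixed ball centred at $x$. Alternatively, let them be global minimizers and let $x\in\overline\Omega$. If
\[
\lim_{r\to0}\limsup_{j\to\infty}\Theta_j(x,r)=0,
\]
then the densities $e_j=e_j(\Q_j)$ are uniformly bounded in a neighbourhood of $x$.
\end{lemma}

\begin{proof}
We use the point selection argument of \cite{Sc}. Given $\eta>0$, Lemma~\ref{le:mono} provides $r\le1$ such that $\Theta_j(z,\rho)\le\eta$ for $|z-x|\le r$, $\rho\le r$ and large $j$. Let $z$ maximize $(r-|z-x|)^2e_j(z)$ on $\overline\Omega\cap\overline B_r(x)$. It suffices to show that the maximum is at most one.

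If it is not, put $\rho=\frac12e_j(z)^{-1/2}<\frac12(r-|z-x|)$. Then $e_j\le4e_j(z)=\rho^{-2}$ in $\Omega\cap B_\rho(z)$. By Lemma~\ref{le:point}, the map $\hat\Q=\Q_j(z+\rho\,\cdot)$ has bounded Laplacian in the part of its domain that lies in $B_{1/2}$. Interior or boundary $W^{2,p}$ estimates bound $\nabla\hat\Q$ in $C^{1/2}$ on the part that lies in $B_{1/4}$. The rescaled potential term is uniformly Lipschitz there, because its gradient is bounded by $|\Delta\hat\Q||\nabla\hat\Q|$. Thus the rescaled energy density is uniformly H\"older continuous, and it equals $\frac14$ at the origin. Hence $\Theta_j(z,\rho)\ge c$, with $c$ independent of $j$, $r$ and $\eta$. This is a contradiction if $\eta<c$.
\end{proof}

We also need a two-parameter form of the compactness theorem of Luckhaus \cite{Lu}.

\begin{lemma}\label{le:comp}
Let $\Q_j$ be solutions that minimize $E_j$ in $B_R$ for their own boundary values, with bounded energies. Suppose that $\mu_j\to\infty$ and $\lambda_j\to\lambda\in[0,\infty]$. Put
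\[
\mathcal M=\Sp^4,\quad F_\lambda=\int\tfrac12|\nabla\Pv|^2+\lambda W(\Pv)\quad\text{if }\lambda<\infty;\qquad
\mathcal M=\Nc,\quad F_\lambda=\int\tfrac12|\nabla\Pv|^2\quad\text{if }\lambda=\infty .
\]
Then a subsequence converges strongly in $W^{1,2}_{\rm loc}(B_R)$ to an $\mathcal M$-valued map $\Pv$. On every ball $G\Subset B_R$, the map $\Pv$ minimizes $F_\lambda$ among $\mathcal M$-valued maps, and $E_j(\Q_j;G)\to F_\lambda(\Pv;G)$.
\end{lemma}

\begin{proof}
We may assume that $\Q_j\to\Pv$ weakly in $W^{1,2}$ and a.e., and that $e_j\,dx$ converges weakly to a measure $\sigma$. Then $\Pv$ is $\mathcal M$-valued and $\sigma\ge F_\lambda(\Pv;\cdot)$. If $\lambda<\infty$, we let $\Pi_\tau$ denote, in this proof only, the radial deformation onto $\Sp^4$. In both cases $f_j(\Pi_\tau\Q)\le K(f_j(\Q)+1)$ near $\mathcal M$, and $f_j\le K$ on $\mathcal M$.

Let $\Pv'$ be $\mathcal M$-valued and equal to $\Pv$ outside $B_{R'}$, where $R'<R$. By Fubini's theorem and Fatou's lemma there is $r\in(R',R)$ such that, along a subsequence, $\int_{\partial B_r}(e_j+|\nabla\Pv|^2)\le K$ and $\Q_j\to\Pv$ a.e.\ on $\partial B_r$. Given a small $\delta>0$, divide $\partial B_r$ into cells that are uniformly bi-Lipschitz to squares of side $\delta$. After averaging over rotations of this grid and passing to a further subsequence, the integral of $e_j+|\nabla\Pv|^2$ over the edges is at most $K/\delta$, and $\Q_j\to\Pv$ a.e.\ on the edges. This convergence is then uniform, by the one-dimensional Sobolev embedding.

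We build a competitor. In $B_{r-\delta}$ it is the rescaled copy of $\Pv'|_{B_r}$, and on $\partial B_r$ it is $\Q_j$. Along the radial segments of the shell $B_r\setminus B_{r-\delta}$ that end on an edge, we first join $\Q_j$ to $\Pi_0\Q_j$ through $\Pi_\tau\Q_j$. We then join $\Pi_0\Q_j$ to $\Pv$ by projecting the straight segment between them onto $\mathcal M$. The map is now defined on the boundary of each three-dimensional cell of the shell, and the sum of the energies on these boundaries is at most $K+o(1)$. Homogeneous extension into each cell multiplies the energy, including the potential term, by at most $K\delta$.

Minimality gives $\sigma(B_r)\le F_\lambda(\Pv';B_r)+K\delta$. Letting $\delta\to0$, we obtain
\[
F_\lambda(\Pv;B_r)\le\sigma(B_r)\le F_\lambda(\Pv';B_r).
\]
So $\Pv$ is minimizing. The choice $\Pv'=\Pv$ shows that $\sigma=F_\lambda(\Pv;\cdot)$, which implies both convergence statements.
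\end{proof}

The use of (H2) to exclude melting goes back to \cite{CL}. Applied just below the scale $\ell$, it gives a bound with absolute constants.

\begin{lemma}\label{le:core}
There are absolute constants $t_1\geq2$ and $K_1$ with the following property. If $t\ge t_1$, and $\Q$ is a solution that minimizes $E$ in $B_\ell(x)$ with $\Theta(x,\ell)\le13\pi$, then $e(\Q)(x)\le K_1\ell^{-2}$.
\end{lemma}

\begin{proof}
Otherwise, after scaling, there are minimizers $\Q_k$ in $B_1$ with $\lambda_k=1$, $\mu_k\to\infty$, $\Theta_k(0,1)\le13\pi$ and $e_k(0)\to\infty$. Choose $r_k\to0$ so slowly that $r_k^2\mu_k\to\infty$ and $r_k^2e_k(0)\to\infty$. By Lemma~\ref{le:mono}, the maps $\Q_k(r_k\,\cdot)$ have energy at most $13\pi$ in $B_1$. By Lemma~\ref{le:comp} with $\lambda=0$, a subsequence converges, together with its energy, to a minimizing harmonic map into $\Sp^4$. This map is smooth by (H2). Lemma~\ref{le:eps} then bounds $r_k^2e_k(0)$, a contradiction.
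\end{proof}

The last lemma is a local variant of the topological results of \cite{DMP1}, from which we take the idea of splitting the pulled-back tangent bundle of $\Sp^2$ into eigenlines.

\begin{lemma}\label{le:top}
Let $\Q$ be real analytic and nowhere zero near a closed ball $G$. Suppose that $b(\Q)>0$ on $\partial G$ and that the leading eigenvector has non-zero degree on $\partial G$. Put
\[
Z_-=G\cap\{b=-1\},\qquad Z_+=\partial G\cup(G\cap\{b=1\}).
\]
Then there are simple closed curves $\Gamma^\pm\subset Z_\pm$ with odd linking number, such that the leading eigenline is non-orientable along $\Gamma^+$. For every regular value $\vartheta\in(-1,\min_{\partial G}b)$, the surface $G\cap\{b=\vartheta\}$ has a component of positive genus.
\end{lemma}

\begin{proof}
The sets $Z_\pm$ are disjoint, compact and semianalytic, so they admit finite triangulations \cite{Lo}. The eigenline $\mathcal L_1$ of the largest eigenvalue is a line bundle on $G\setminus Z_-$. The eigenline $\mathcal L_3$ of the smallest eigenvalue is a line bundle on $G\setminus Z_+$.

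Suppose that $\mathcal L_1$ has a unit section $\n$ over $Z_+$. It extends to a neighbourhood of $Z_+$ in $G\setminus Z_-$. By Sard's theorem this neighbourhood contains a smooth compact region $Y\supset Z_+$ with $\partial Y=\partial G\cup S$, where $S$ is a closed surface, possibly empty, disjoint from $Z_+$. On each component of $S$, the plane bundle $\n^*T\Sp^2=\n^\perp$ contains $\mathcal L_3$. It therefore has a nowhere vanishing section on a double cover, so its Euler number $2\deg\n$ is zero. The total degree of $\n$ on $\partial Y$ is also zero. Hence the degree on $\partial G$ vanishes, contrary to the hypothesis.

Thus $\mathcal L_1$ is non-orientable along some simple closed edge path $\Gamma^+\subset Z_+$. Extend $\mathcal L_1$ to $\R^3\setminus Z_-$ by making it constant on the rays outside $G$. Its first Stiefel--Whitney class shows that $\Gamma^+$ is non-zero in $H_1(\R^3\setminus Z_-;\Z_2)$. By Alexander duality, $\Gamma^+$ has odd linking number with a class in $H_1(Z_-;\Z_2)$. That class is a sum of simple closed edge paths, and one of them is the required $\Gamma^-$.

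Finally, the closed surface $S_\vartheta=G\cap\{b=\vartheta\}$ is the boundary of $Y'=\R^3\setminus(G\cap\{b<\vartheta\})$. Since $\Gamma^+\subset Y'\subset\R^3\setminus Z_-$, we have $H_1(Y';\Z_2)\ne0$. By the Mayer--Vietoris sequence this group is a direct summand of $H_1(S_\vartheta;\Z_2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:core}]
We have $E_j(\Q_j;\Omega)\le E_0$ and $\lambda_j\to\infty$. A subsequence therefore converges weakly to an admissible $\Nc$-valued map $\Q^0$. By lower semicontinuity, $\Q^0$ is a limiting harmonic map, the convergence is strong, and $\int_\Omega f_j(\Q_j)\to0$. By (H1) and Lemma~\ref{le:eps}, $e_j$ is uniformly bounded on compact subsets of $\overline\Omega\setminus\Sigma$. So $\Q_j\to\Q^0$ uniformly on these sets.

\medskip
(i) Choose $r$ such that $\lim_j\Theta_j(x_i,r)<\frac{25}2\pi$. If $r_1$ is small enough, $|x-x_i|\le r_1$ and $j$ is large, then
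\[
\Theta_j(x,\ell_j)\le\Theta_j(x,r-r_1)\le\frac r{r-r_1}\Theta_j(x_i,r)\le13\pi .
\]
Lemma~\ref{le:core} gives
\begin{equation}\label{eq:corebd}
e_j\le K_1\ell_j^{-2}\qquad\text{in }B_{r_1}(x_i).
\end{equation}
By Lemma~\ref{le:point}, $1-|\Q_j|^2\le K_0K_1\lambda_j/\mu_j$ in $B_{r_1/2}(x_i)$. The ratio $\lambda/\mu=h_+/t$ depends only on $t$ and tends to zero. We fix $t_0\ge t_1$ such that $K_0K_1h_+/t\le\frac34$ for $t\ge t_0$. Then $|\Q_j|\ge\frac12$ near $\Sigma$, and hence in all of $\overline\Omega$, for large $j$.

The director of $\Q^0$ has degree $\pm1$ on $\partial G_i$, by (H1). By uniform convergence, Lemma~\ref{le:top} applies to $\Q_j$ in $G_i$. In particular we can choose $a_{ij}\in G_i$ with $b(\Q_j(a_{ij}))=-1$, and necessarily $a_{ij}\to x_i$. Monotonicity, used as above with $r\to0$, gives
\begin{equation}\label{eq:12pi}
\limsup_{j\to\infty}\Theta_j(a_{ij},r_j)\le12\pi\qquad\text{whenever }r_j\to0 .
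\end{equation}

\emph{Claim. If $r_j\to0$ and $r_j/\ell_j\to\infty$ along a subsequence, then a further subsequence of $\Q_j(a_{ij}+r_j\,\cdot)$ converges to a unit hedgehog locally uniformly in $\R^3\setminus\{0\}$, with locally bounded energy densities there.}

For fixed $t$, compare \cite{GZ}. By \eqref{eq:12pi} and Lemma~\ref{le:comp} with $\lambda=\infty$, a subsequence converges to an $\Nc$-valued local minimizer on $\R^3$ whose normalized energy on every ball $B_R$ is at most $12\pi$. The rescaled density at the origin is at least $(r_j/\ell_j)^2/8$, because $W\ge\frac18$ when $b=-1$. By Lemma~\ref{le:eps}, the limit is singular at the origin. By (H1), its normalized energy is identically $12\pi$, so it is homogeneous and equals some $\Hv_T$. Lemma~\ref{le:eps}, applied away from the origin, completes the proof of the Claim.

It follows that $e_j\le Kd_j^{-2}$ in $\overline\Omega$. Indeed, suppose that $d_j(z_j)^2e_j(z_j)\to\infty$ along a subsequence. Then we may assume that $z_j\to x_i$ for some $i$, and \eqref{eq:corebd} forces $|z_j-a_{ij}|/\ell_j\to\infty$. This contradicts the Claim with $r_j=|z_j-a_{ij}|$.

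Since $d_j$ is $1$-Lipschitz, Lemma~\ref{le:point} applies at each $x$ with $r=c\,d_j(x)$. We obtain
\begin{equation}\label{eq:all}
e_j+\mu_j(1-|\Q_j|^2)+\lambda_j\dist(\Q_j,\Nc)+|\Delta\Q_j|\le Kd_j^{-2}.
\end{equation}
This proves (i), because $\lambda_j^{-1}=\ell_j^2$ and $\mu_j^{-1}\sim t_j^{-1/2}\ell_j^2$.

\medskip
(ii) By Lemma~\ref{le:top}, only the size of $\Gamma^-$ remains to be estimated. The bound on $\dist(\Q_j,\Nc)$ gives $\Gamma^-\subset B_{K\ell_j}(a_{ij})$. Also $|\nabla b(\Q_j)|\le K/\ell_j$, so $b(\Q_j)\le-\frac12$ on the ball of radius $c\ell_j$ about any point where $b(\Q_j)=-1$. Such a ball does not meet $\Gamma^+$. It therefore cannot contain $\Gamma^-$, which links $\Gamma^+$. Hence $\diam\Gamma^-\ge c\ell_j$.

\medskip
(iii) The upper bounds follow from (i). Along every ray from $a_{ij}$, the function $b(\Q_j)$ rises from at most $-\frac12$ to $0$ between the radii $c\ell_j$ and $K\ell_j$. This gives the lower bounds for the gradient and for the diameter. It also gives the area bound, because radial projection onto $\partial B_{c\ell_j}(a_{ij})$ is $1$-Lipschitz outside that ball. Finally, the Cauchy--Schwarz inequality on each ray gives
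\[
\int_{B_{K\ell_j}(a_{ij})}|\nabla\Q_j|^2\ge c\ell_j .
\]
Test the second inequality in \eqref{eq:phi} with a cut-off function that equals one on this ball and vanishes outside the ball of twice the radius. We find
\[
c\ell_j\le K(\ell_j^{-2}+\mu_j)\,\ell_j^3\max_{G_i}(1-|\Q_j|^2).
\]
Thus $\max_{G_i}(1-|\Q_j|)\ge c\lambda_j/\mu_j\ge c\,t_j^{-1/2}$.

\medskip
(iv) By \eqref{eq:all}, the rescaled maps have bounded Laplacians, so a subsequence converges in $C^1_{\rm loc}$ to a map $\Pv=\Pv_i$. By Lemma~\ref{le:comp} with $\lambda=1$, it is $\Sp^4$-valued and minimizes $F$ on balls. Being $C^1$, it is smooth. By \eqref{eq:all} and \eqref{eq:12pi},
\begin{equation}\label{eq:P}
|\nabla\Pv(x)|\le\frac K{|x|},\qquad \dist(\Pv(x),\Nc)\le\frac K{|x|^2},\qquad \mathcal E(r):=F(\Pv;B_r)\le12\pi r .
\end{equation}
By the Claim and a diagonal argument, every sequence $r\to\infty$ has a subsequence along which $\Pv(r\,\cdot)$ converges uniformly on $\Sp^2$ to a unit hedgehog. For large $r$, the director $\n_r:\Sp^2\to\Sp^2$ of $\Pi\Pv(r\,\cdot)$ therefore has degree $\pm1$, and so $\int_{\Sp^2}|\nabla\n_r|^2\ge8\pi$. Define
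\[
g(r)=\frac32\Big(\int_{\Sp^2}|\nabla\n_r|^2-8\pi\Big)+\frac12\int_{\partial B_r}|\partial_r\Pv|^2\ge0 .
\]
By \eqref{eq:Pi} and \eqref{eq:P}, $g(r)\le\mathcal E'(r)-12\pi+Kr^{-2}$. Since $\mathcal E(r)\le12\pi r$, the function $g$ is integrable at infinity. Consequently
\begin{equation}\label{eq:rate}
\int_r^\infty\big\|\partial_\rho[\Pv(\rho\,\cdot)]\big\|_{L^2(\Sp^2)}\,d\rho\le\int_r^\infty\frac{\sqrt{2g(\rho)}}\rho\,d\rho=o(r^{-1/2}).
\end{equation}
The limiting hedgehog $\Hv_T$ is therefore unique, which proves (iv).

\medskip
(v) \emph{Step 1: upper bound.} Take any limiting harmonic map, and suppose that it has $N'$ singular points. Fix $R>0$. By (H1), along subsequences, its blow-ups at scale $\ell_j$ about a singular point $z$ converge to some $\Hv_T$. Replace the map in $B_{R\ell_j}(z)$ by a rescaled minimizer for $m(R)$. In $B_{2R\ell_j}(z)\setminus B_{R\ell_j}(z)$, interpolate linearly between $\Hv_T(\cdot-z)$ and the original map, and project onto $\Nc$. This changes the energy by $\ell_j(m(R)-12\pi R+o(1))$. Hence
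\begin{equation}\label{eq:up}
\limsup_{j\to\infty}\frac{E_j(\Q_j;\Omega)-E_0}{\ell_j}\le-N'\big(12\pi R-m(R)\big)\qquad\text{for all }R>0 .
\end{equation}

\emph{Step 2: lower bound.} Fix large radii $R_i$, and write $\mathcal E_i$, $g_i$ for the functions associated with $\Pv_i$. Define an admissible $\Nc$-valued map as $\Pi\Q_j$ outside the balls $B_{R_i\ell_j}(a_{ij})$, and by homogeneous extension inside them. Outside the balls, \eqref{eq:Pi} and (i) give $|\nabla\Pi\Q_j|^2\le|\nabla\Q_j|^2+K\ell_j^2d_j^{-4}$. The last term has integral at most $K\ell_j^2+K\ell_j\sum_iR_i^{-1}$. By (iv), the homogeneous extension in the $i$-th ball has energy at most $\ell_jR_i(12\pi+g_i(R_i)+o(1))$, whereas $\Q_j$ has energy $\ell_j(\mathcal E_i(R_i)+o(1))$ there. The new map has energy at least $E_0$, so
\begin{equation}\label{eq:low}
\liminf_{j\to\infty}\frac{E_j(\Q_j;\Omega)-E_0}{\ell_j}\ge\sum_{i=1}^N\Big(\mathcal E_i(R_i)-12\pi R_i-R_ig_i(R_i)-\frac K{R_i}\Big).
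\end{equation}

\emph{Step 3: $0<\gamma<\infty$.} In the unit ball with radial data we have $N'\ge1$. There \eqref{eq:up} and \eqref{eq:low} show that $\gamma<\infty$. By (H2), $\Hv_T$ does not minimize the Dirichlet energy in $B_1$ among $\Sp^4$-valued maps. Scaling a better competitor gives $m(R)\le(12\pi-c)R+KR^3$. Taking $R$ small, we get $\gamma>0$.

\emph{Step 4: the two bounds match.} Fix $i$ and drop it from the notation. Since $g$ is integrable, there is a sequence $R\to\infty$ along which $Rg(R)\to0$. Choose the sign of $\n_R$ so that $v_R(\omega)=\n_R(\omega)-T\omega$ tends to zero uniformly on $\Sp^2$. By \eqref{eq:rate}, $\|v_R\|_{L^2}^2=o(1/R)$. For any unit vector field $\n=T\omega+v$ on $\Sp^2$, the relations $-\Delta_{\Sp^2}\omega=2\omega$ and $2\,T\omega\cdot v=-|v|^2$ give
\begin{equation}\label{eq:id}
\int_{\Sp^2}|\nabla\n|^2-8\pi=\int_{\Sp^2}\big(|\nabla v|^2-2|v|^2\big).
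\end{equation}
Hence $\|v_R\|^2_{W^{1,2}}=o(1/R)$.

We construct a competitor for $m(2R)$. In $B_{R/2}$ it equals $\Pv$. In $B_R\setminus B_{R/2}$ it equals $\Pi_{2-2|x|/R}\Pv$; by \eqref{eq:Pi} and \eqref{eq:P}, this raises the energy by at most $K/R$. In $B_{2R}\setminus B_R$ it is $\Nc$-valued, with director
\[
\frac{T\omega+\tau v_R(\omega)}{|T\omega+\tau v_R(\omega)|},\qquad \omega=\frac x{|x|},\quad \tau=2-\frac{|x|}R .
\]
For each $\tau$, this director differs from $T\omega$ by at most $K\|v_R\|_{W^{1,2}}$ in $W^{1,2}(\Sp^2)$. Its radial derivative is at most $K|v_R|/R$. By \eqref{eq:id}, the energy in this shell is at most $12\pi R+KR\|v_R\|_{W^{1,2}}^2=12\pi R+o(1)$. Therefore
\[
24\pi R-\gamma\le m(2R)\le\mathcal E(R)+12\pi R+o(1).
\]
Letting each $R_i\to\infty$ along such a sequence, we see that the left side of \eqref{eq:low} is at least $-N\gamma$. By \eqref{eq:up}, the corresponding upper limit is at most $-N'\gamma$. Thus $N'\le N$. Choosing $\Q^0$ itself in Step 1 gives the expansion.
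\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rigid}]
(i) The solution $\Q$ is real analytic. So is $|\Q|^6-6(\tr\Q^3)^2$, which vanishes on a set of positive measure and hence everywhere. Thus $\Q$ is uniaxial throughout $\Omega$.

It suffices to prove (a) or (b) on one small ball. Indeed, let $\n$ be the director in (a) or (b), and define $s=\frac32\,\n\cdot\Q\n$. The required identities are then analytic on the connected set $\Omega$, respectively $\Omega\setminus\{a\}$. We may therefore work on a small ball on which $s$ and $\n$ are analytic, $s\ne0$ and $\nabla\n\neq0$, and we must prove (b). We shrink the ball whenever necessary.

\medskip
\emph{Step 1: the equations.} By invariance, for $\Q$ as in \eqref{eq:uni},
\[
L^{-1}Df_B(\Q)=\psi(s)\Big(\n\otimes\n-\frac\I3\Big),\qquad \psi(s)=\frac3{2L}\frac d{ds}f_B\Big(s\Big(\n\otimes\n-\frac\I3\Big)\Big).
\]
The function $\psi$ is real analytic on $\R$. There is no invariant linear form on $S_0$, and the invariant polynomials of degree $2$, $3$, $4$ are the multiples of $\tr\Q^2$, $\tr\Q^3$, $(\tr\Q^2)^2$. The hypothesis on $f_B$ thus says that
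\begin{equation}\label{eq:psi}
\psi(u)=\psi_ku^k+O(u^{k+1})\quad\text{as }u\to0,\qquad \psi_k\ne0,\quad k\in\{1,2,3\}.
\end{equation}
For \eqref{eq:fB} we have $L\psi(u)=Au-\frac B3u^2+\frac{2C}3u^3$.

As in \cite{La}, we decompose \eqref{eq:EL0} according to $\R^3=\R\n\oplus\n^\perp$ and obtain
\begin{gather}
\Delta s=3|\nabla\n|^2s+\psi(s),\label{eq:s}\\
s\Delta\n+2(\nabla s\cdot\nabla)\n+s|\nabla\n|^2\n=0,\qquad 2\sum_l\partial_l\n\otimes\partial_l\n=|\nabla\n|^2(\I-\n\otimes\n).\label{eq:n}
\end{gather}
Let $w$ be a complex stereographic coordinate of $\n$, so that the metric of $\Sp^2$ is $4|dw|^2/(1+|w|^2)^2$. From now on the dot denotes the complex \emph{bilinear} product. The second equation in \eqref{eq:n} says that $\nabla\operatorname{Re}w$ and $\nabla\operatorname{Im}w$ are orthogonal and have equal length. The first is the harmonic map equation with weight $s^2$, namely $\operatorname{div}(s^2\nabla w)=2s^2\bar w\,(\nabla w\cdot\nabla w)/(1+|w|^2)$. Hence
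\begin{equation}\label{eq:w}
\nabla w\cdot\nabla w=0,\qquad 2\nabla s\cdot\nabla w+s\Delta w=0,\qquad |\nabla\n|^2=\frac{4\,\nabla w\cdot\nabla\bar w}{(1+w\bar w)^2}.
\end{equation}
Put $Z=\nabla w\ne0$ and $H=\nabla^2w$. Differentiating $Z\cdot Z=0$ gives $HZ=0$.

In Steps 2--4 we prove that $\Delta w\equiv0$. Suppose, for a contradiction, that $\Delta w(x_0)\ne0$ at some point $x_0$.

\medskip
\emph{Step 2: complex coordinates.} The description of horizontally conformal maps by complex null planes is classical in twistor theory; see \cite{BW,BE}. We derive the coordinates that we need directly.

Extend $s$, $w$ and $\bar w$ holomorphically to a neighbourhood of $x_0$ in $\mathbb C^3$, and denote the extension of $\bar w$ by $\tilde w$. Equations \eqref{eq:s} and \eqref{eq:w} persist. Let
\[
\m(\zeta)=\Big(\frac{1-\zeta^2}2,\ \frac{i(1+\zeta^2)}2,\ \zeta\Big).
\]
The vectors $\m,\m',\m''$ form a basis of $\mathbb C^3$. Their only non-zero products are $\m'\cdot\m'=1$ and $\m\cdot\m''=-1$, so
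\begin{equation}\label{eq:I}
\I=\m'\otimes\m'-\m\otimes\m''-\m''\otimes\m .
\end{equation}
After reflecting the variable $x_2$ if necessary, $Z_1-iZ_2\ne0$. Since $Z$ is null, we can write
\[
Z=\frac{\m(\zeta)}p,\qquad\text{where } p=\frac1{Z_1-iZ_2},\quad \zeta=pZ_3 .
\]
Consider the vector fields $D_0=\m(\zeta)\cdot\nabla$, $D_1=\m'(\zeta)\cdot\nabla$ and $D_2=\m''\cdot\nabla$. We have $D_0w=D_1w=0$. Also $D_0Z=pHZ=0$, so $D_0\zeta=D_0p=0$. It follows that $D_1\zeta=p\,\Delta w\neq0$. Thus $d\zeta$ and $dw$ are independent, and every holomorphic function annihilated by $D_0$ is locally a function of $(\zeta,w)$.

In particular $\m(\zeta)\cdot x=\xi(\zeta,w)$ for some holomorphic $\xi$. Differentiating this relation and using $\m\cdot dx=p\,dw$, we get $p=\xi_w$ and $\m'\cdot x=\xi_\zeta$. Define
\[
\tau=\m''\cdot x-\xi_{\zeta\zeta},\qquad \kappa=\xi_{\zeta\zeta\zeta}.
\]
Then
\[
\m\cdot dx=p\,dw,\qquad \m'\cdot dx=p_\zeta\,dw-\tau\,d\zeta,\qquad \m''\cdot dx=d\tau+p_{\zeta\zeta}\,dw+\kappa\,d\zeta .
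\]
The three forms on the left are independent. So $(\zeta,w,\tau)$ are local coordinates and $\tau\ne0$. On $D_0$, $D_1$, $D_2$ these forms take the values $(0,0,-1)$, $(0,1,0)$, $(-1,0,0)$ respectively. Therefore
\begin{equation}\label{eq:D}
D_0=-\partial_\tau,\qquad D_1=-\frac1\tau(\partial_\zeta-\kappa\,\partial_\tau),\qquad D_2=\frac1p\big(-\partial_w+p_\zeta D_1+p_{\zeta\zeta}\,\partial_\tau\big),
\end{equation}
where $p$ and $\kappa$ do not depend on $\tau$.

For any function $u$ we have $D_1^2u=\nabla^2u(\m',\m')-\tau^{-1}D_2u$, because $D_1\zeta=-1/\tau$. We also have $D_0D_2u=\nabla^2u(\m,\m'')$, because $\m''$ is constant. By \eqref{eq:I},
\begin{equation}\label{eq:ops}
\nabla w\cdot\nabla u=-\frac{u_\tau}p,\qquad \nabla u\cdot\nabla u=(D_1u)^2+2u_\tau D_2u,\qquad \Delta u=D_1^2u+\Big(2\partial_\tau+\frac1\tau\Big)D_2u .
\end{equation}

\emph{Step 3: integration in $\tau$.} We have $\Delta w=-1/(p\tau)$, so the second equation in \eqref{eq:w} reads $2s_\tau+s/\tau=0$. Hence
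\[
s=\alpha(\zeta,w)\,\tau^{-1/2},\qquad\alpha\neq0 .
\]
In the next three sentences, combinations have coefficients that depend only on $(\zeta,w)$. By \eqref{eq:D}, $D_1^2s$ is a combination of $\tau^{-5/2},\tau^{-7/2},\tau^{-9/2}$, and $D_2s$ is a combination of $\tau^{-1/2},\tau^{-3/2},\tau^{-5/2}$. The operator $2\partial_\tau+1/\tau$ annihilates $\tau^{-1/2}$. Therefore $\Delta s/s$ is a combination of $\tau^{-2},\tau^{-3},\tau^{-4}$, with no term in $\tau^{-1}$.

Now put $y=\tilde w/(1+w\tilde w)$. Then
\begin{equation}\label{eq:y}
\nabla y+y^2\nabla w=\frac{\nabla\tilde w}{(1+w\tilde w)^2}.
\end{equation}
By \eqref{eq:w} and \eqref{eq:ops}, the holomorphic extension of $|\nabla\n|^2$ is $4\nabla w\cdot\nabla y=-4y_\tau/p$. So \eqref{eq:s} becomes
\[
y_\tau=\frac p{12}\Big(\frac{\psi(s)}s-\frac{\Delta s}s\Big).
\]
Let $s_0=s(x_0)$, a non-zero real number. Let $\Phi$ be a primitive of $-\psi(u)/(6u^4)$ on the component of $\R\setminus\{0\}$ that contains $s_0$, extended holomorphically near $s_0$. Since $s_\tau=-s^3/(2\alpha^2)$, integration gives
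\begin{equation}\label{eq:yform}
y=p\,\alpha^2\,\Phi(s)+\sum_{l=0}^3c_l(\zeta,w)\,\tau^{-l}
\end{equation}
with holomorphic coefficients $c_l$.

\medskip
\emph{Step 4: the conjugate equation.} Conjugating the first equation in \eqref{eq:w} at real points gives $\nabla\tilde w\cdot\nabla\tilde w=0$. The vector \eqref{eq:y} is thus null. By \eqref{eq:ops}, this means that
\begin{equation}\label{eq:eik}
2y_\tau\,\big(y^2-p\,D_2y\big)=p\,(D_1y)^2 .
\end{equation}
Compute $y_\tau$, $y_\zeta$ and $y_w$ from \eqref{eq:yform}. Then fix $(\zeta,w)$ at its value at $x_0$ and put $\tau=r\,\tau(x_0)$ with $r$ real, so that $s=s_0r^{-1/2}$ is real. Each of $y$, $\tau y_\tau$, $y_\zeta$, $y_w$ is now a linear combination, with constant coefficients, of
\[
\Phi(s),\quad s\Phi'(s),\quad 1,\quad r^{-1},\quad r^{-2},\quad r^{-3}.
\]
In particular $y=p\alpha^2\Phi(s)+O(1)$ and $\tau y_\tau=-\frac12p\alpha^2s\Phi'(s)+O(1/r)$. These explicit expressions are real analytic in $r\in(0,\infty)$. They satisfy \eqref{eq:eik} near $r=1$, and hence for all $r>0$. No continuation of the solution $\Q$ itself is needed here.

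Let $r\to\infty$. By \eqref{eq:psi}, $|\Phi(s)|$ is of order $|s|^{k-3}$ if $k<3$, and of order $|\log|s||$ if $k=3$. In both cases $|\Phi(s)|\to\infty$ and $c\le|s\Phi'(s)|\le K|\Phi(s)|$. Using \eqref{eq:D}, we get for large $r$
\[
|y|\ge c|\Phi(s)|,\qquad |y_\tau|\ge\frac cr,\qquad |D_1y|\le\frac{K|\Phi(s)|}r,\qquad |D_2y|\le K|\Phi(s)| .
\]
Dividing \eqref{eq:eik} by $2y_\tau$, we obtain
\[
c\,|\Phi(s)|^2\le K|\Phi(s)|+\frac Kr|\Phi(s)|^2,
\]
which is false for large $r$. This contradiction proves that $\Delta w\equiv0$.

\medskip
\emph{Step 5: the case $\Delta w\equiv0$.} We return to the real ball. By \eqref{eq:w}, $\nabla s\cdot Z=0$. Let $U$ be a real unit vector field orthogonal to $\operatorname{Re}Z$ and $\operatorname{Im}Z$. Then $\partial_U\n=0$, and $\nabla s$ is parallel to $U$.

Differentiating $U\cdot Z=0$ gives $\partial_vU\cdot Z=-H(U,v)$ for every vector $v$. Since $HZ=0$, we have $H(U,U)=\Delta w=0$. Taking $v=U$ and $v=Z$, we find
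\[
\partial_UU=0,\qquad \partial_ZU=\sigma Z
\]
for some complex function $\sigma$. Thus $\nabla U$ has eigenvalues $0,\sigma,\bar\sigma$. Taking $v=\bar Z$ gives $H(U,\bar Z)=-\bar\sigma\,Z\cdot\bar Z$. This identity and the divergence of $\partial_UU=0$ yield
\begin{equation}\label{eq:ric}
\partial_U|\nabla\n|^2=-(\sigma+\bar\sigma)|\nabla\n|^2,\qquad \partial_U(\sigma+\bar\sigma)=-(\sigma^2+\bar\sigma^2).
\end{equation}

We claim that $\sigma$ is real on some ball. If $\nabla s\ne0$ on a ball, then $U$ is the unit normal of the level surfaces of $s$ there. Their shape operator is symmetric, so $\sigma$ is real. If instead $s$ is constant, then $|\nabla\n|$ is a non-zero constant by \eqref{eq:s}. Then \eqref{eq:ric} gives first $\sigma+\bar\sigma=0$ and next $\sigma=0$.

Hence $\nabla U=\sigma(\I-U\otimes U)$ is symmetric, and $U$ is a gradient. The surfaces orthogonal to $U$ are totally umbilic, and the integral curves of $U$ are straight lines. These surfaces are therefore pieces of parallel planes or of concentric spheres. The function $s$ is constant on each of them. So is $\Delta s$, and by \eqref{eq:s} so is $|\nabla\n|$.

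The restriction of $\n$ to each surface is conformal with a constant non-zero factor, so it is a local homothety into $\Sp^2$. By Gauss's theorem the surface is not a plane. The surfaces are thus spheres about a point $a$, and $\n$ depends only on $(x-a)/|x-a|$. A local homothety between unit spheres is a local isometry, again by Gauss's theorem, and hence the restriction of some $T\in O(3)$. This proves (b).

\medskip
(ii) We use the original variables. Critical points are smooth up to the boundary. Alternative (a) would make $\Q_b$ constant, so (b) holds, and $s=s_+$ on $\partial\Omega\setminus\{a\}$.

Suppose that $x-a$ is not normal to $\partial\Omega$ at some boundary point $x$. The nearby spheres centred at $a$ then cross $\partial\Omega$ transversally. Since $s$ is locally constant on these spheres, $s=s_+$ on an open subset of $\Omega$. But $\psi(s_+)=0$ and $|\nabla\n|^2=2/|x-a|^2$, so this contradicts \eqref{eq:s}.

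Thus $|x-a|$ is locally constant on $\partial\Omega$, and every component of $\partial\Omega$ is a sphere centred at $a$. Being bounded and connected, $\Omega$ is a ball or a shell, and $s$ is a function of $|x-a|$.
\end{proof}

\section{Conclusions}\label{sec:4}

Theorem~\ref{th:core} shows that, below a universal reduced temperature, every point defect of the limiting harmonic map is resolved without melting. The core has size $\ell$ and carries the main topological features of the biaxial torus conjectured in \cite{HMP}: a negatively uniaxial ring, a positively uniaxial curve passing through it, and level surfaces of positive genus between the two. We have not proved that the ring is unique or round, or that these surfaces have genus exactly one. In the low-temperature limit, these questions lead to the classification of the entire minimizers $\Pv_i$. The threshold $t_0$ comes from a compactness argument, and we do not know its optimal value or the value of $\gamma$.

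Theorem~\ref{th:rigid} completes the classification of uniaxial equilibria for the standard LdG energy with one elastic constant. The two possibilities raised in the conclusions of \cite{HMP}, namely non-radial uniaxial deformations of the hedgehog and uniaxial configurations made of several hedgehogs, never occur as exact solutions. For the potential $|\Q|^6$, which falls outside the theorem, other uniaxial solutions do exist, and it would be interesting to classify them.

\end{document}
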